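\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NL}{\mathcal{N}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Asymptotic stability in the 3d quasi-geostrophic equation]{On the asymptotic stability of rest in the 3d quasi-geostrophic equation on the $\beta$-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

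\begin{abstract}
Smooth solutions of the inviscid, continuously stratified quasi-geostrophic equation on $\R^3$ exist for all time. We determine their long time behavior near the state of rest when the Coriolis parameter varies with latitude. Small localized data, with no symmetry, give solutions that decay at the sharp rate $t^{-1}$, scatter to linear Rossby waves, and form a wake of zonal jets to the west. For small Schwartz data every Sobolev norm stays bounded.

The dispersion relation is degenerate, and its decay rate is not integrable. The proof rests on an exact factorization of the nonlinearity, which shows that it vanishes to second order when two waves have the same group velocity, and on the faster dispersion of the meridional velocity.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}
This article concerns the quasi-geostrophic equation, the basic model for large scale motions of a rapidly rotating, continuously stratified fluid \cite{Cha71,Ped}. We work on $\R^3$, without viscosity, with uniform stratification and with a Coriolis parameter that depends linearly on the latitude. Let $x_1$ point east, $x_2$ north and $x_3$ up. In suitable units, the potential vorticity perturbation $q:\R_+\times\R^3\to\R$ solves
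\begin{equation}\label{eq:QG}
\begin{cases}
\partial_tq+u\cdot\nabla q+\partial_1\psi=0,\\
u=(-\partial_2\psi,\partial_1\psi,0),\qquad \Delta\psi=q.
\end{cases}
\end{equation}
The term $\partial_1\psi=u_2$ is the $\beta$-effect. Solutions of the linearized equation are the Rossby waves $e^{it\Lambda}f$, where $\Lambda$ is the Fourier multiplier
\[
\Lambda(\xi)=\frac{\xi_1}{|\xi|^2},\qquad \xi=(\xi_1,\xi')\in\R\times\R^2.
\]

Chae \cite[Theorem 1.1]{Chae} proved that for $\nabla\psi(0)\in H^m(\R^3)$, $m>7/2$, there is a unique global solution with $\nabla\psi\in C([0,\infty);H^m)$. Our main result describes these solutions for all time when the data are small and localized.

\begin{theorem}\label{thm:main}
Let $1<\sigma<\frac32$ and $\sigma_0>\sigma$. There exist $N\in\mathbb N$ and $\eps_0,\kappa>0$ such that if
\begin{equation}\label{eq:data}
\norm{q_0}_{H^N}+\norm{\ip{x}^{\sigma_0}q_0}_{L^2}\le\eps\le\eps_0,
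\end{equation}
then the solution of \eqref{eq:QG} with $q(0)=q_0$ has the following properties for $t\ge0$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item (Decay) There holds
\begin{equation}\label{eq:maindecay}
\norm{\nabla\psi(t)}_{W^{2,\infty}}\lesssim\eps\ip{t}^{-1},\qquad
\norm{u_2(t)}_{W^{2,\infty}}\lesssim\eps\ip{t}^{-\sigma}.
\end{equation}
\item (Scattering) There is $f_\infty\in H^6$ such that $\norm{q(t)-e^{it\Lambda}f_\infty}_{H^6}\lesssim\eps^2\ip{t}^{-\kappa}$.
\item (Sobolev bounds) If $q_0\in H^n$ for an integer $n\ge1$, with no restriction on the size of this norm, then
\begin{equation}\label{eq:polylog}
\norm{q(t)}_{H^n}\le C_n\norm{q_0}_{H^n}\big(\log(e+t)\big)^{n^2+2n}.
\end{equation}
For every $s<n$ we have $\sup_t\norm{q(t)}_{H^s}<\infty$ and $\norm{q(t)-e^{it\Lambda}f_\infty}_{H^s}\to0$.
\item (Zonal wake) For $k>0$ and $1\le|\alpha|\le3$, locally uniformly in $x=(x_1,x')$,
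\begin{equation}\label{eq:wake}
\lim_{t\to\infty}t\,(\partial^\alpha\psi)(t,x-tk^{-2}e_1)=\partial^\alpha\Psi_k[f_\infty](x),\qquad
\Psi_k[f](x):=-\frac{k^2}{8\pi^2}\int_{\mathbb S^1}e^{ikx'\cdot\omega}\widehat f(0,k\omega)\,d\omega.
\end{equation}
Moreover, $\norm{\Psi_k[f_\infty]-\Psi_k[q_0]}_{W^{3,\infty}}\le C_k\eps^2$.
\end{enumerate}
\end{theorem}

By Hardy's inequality, \eqref{eq:data} implies $\nabla\psi(0)\in H^{N+1}$, so Chae's theorem applies. The restrictions to circles in \eqref{eq:wake} are Sobolev traces. We add some remarks on the statement and its context.

\begin{enumerate}[leftmargin=*]
\item No symmetry or vanishing moment is required of $q_0$. The rate $t^{-1}$ is sharp. Indeed, let $q_0$ be a small nonzero multiple of a Schwartz function whose zonal integral $\int q_0\,dx_1$ is not identically zero. Then $\partial_2\Psi_k[q_0]\not\equiv0$ for some $k$, and (d) gives $\liminf_{t\to\infty}t\norm{u_1(t)}_{L^\infty}>0$. Since $\Psi_k$ does not depend on $x_1$, an observer who moves west at speed $k^{-2}$ sees zonal jets of wave number $k$.

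\item The existence theory for $3d$ quasi-geostrophic flow is well developed. Besides \cite{Chae} we mention \cite{BB} for global solutions and a rigorous derivation in a horizontally periodic layer, and \cite{PV,NV} for the half space. For \eqref{eq:QG}, the estimates of \cite{Chae} treat the $\beta$-term as a source. They give no decay, and do not exclude doubly exponential growth of Sobolev norms. To our knowledge, Theorem \ref{thm:main} is the first decay or scattering result for \eqref{eq:QG}.

\item The closest earlier work concerns the $2d$ $\beta$-plane equation, in which the dependence on $x_3$ is dropped. Elgindi and Widmayer \cite{EW} proved stability up to times $\eps^{-M}$ for every $M$. Pusateri and Widmayer \cite{PW} proved global decay and scattering, with a bound $\eps\ip{t}^{C\eps}$ for the highest Sobolev norm. Recent work on this model treats the linearization at Couette flow \cite{BFI}, viscosity \cite{Yos} and forced periodic flows \cite{FFM}. In $2d$ the Hessian of the dispersion relation is nondegenerate. In $3d$ it degenerates on the whole plane $\xi_1=0$, so that the additional dimension does not improve the decay rate. Moreover, the linear part of \eqref{eq:QG} is invariant under rotations about $e_1$ and the nonlinearity under rotations about $e_3$. No rotation vector field commutes with the equation.

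\item The $\beta$-effect is essential. Without it, every $q_0$ that is invariant under rotations about $e_3$ is stationary, and there are also rotating patches \cite{GHM}. If $q$ solves \eqref{eq:QG}, then $\beta q(\beta t,x)$ solves the equation with $\beta\partial_1\psi$ in place of $\partial_1\psi$. Thus the theorem applies to any given Schwartz datum once $\beta$ is large. In this regime (c) rules out the transfer of enstrophy to arbitrarily small scales that characterizes geostrophic turbulence \cite{Cha71}, in agreement with the picture of Rhines \cite{Rhi}.

\item We do not reach the endpoint $\sigma=\frac32$, which is the linear decay rate of $u_2$, and we have not tried to make $N$ small. Variable stratification and boundaries are not treated here.
\end{enumerate}

\subsection{The method}
We estimate the profile $f=e^{-it\Lambda}q$ in a weighted norm $X$, in the framework of space-time resonances \cite{GMS}. The norm is built from pieces localized in space and frequency, as in \cite{IP,PW}.

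\subsubsection*{Linear Decay}
Since $\det\nabla^2\Lambda=8\xi_1|\xi|^{-10}$, unit frequency waves with $|\xi_1|\sim\delta$ decay like $t^{-3/2}\delta^{-1/2}$. The sum over $\delta$ decays like $t^{-1}$, but one derivative $\partial_1$ restores the rate $t^{-3/2}$ and the corresponding Strichartz estimates. Here we use two techniques that Guo, Huang, Pausader and Widmayer \cite{GHPW} applied to inertial waves: dyadic localization in the distance to the degenerate plane, and reduction of the oscillatory integral to half planes through the symmetry axis of $\Lambda$.

\subsubsection*{Nonlinear Analysis}
The argument has three steps.
\begin{enumerate}[leftmargin=*]
\item Pusateri and Widmayer \cite{PW} found that the symmetrized $2d$ nonlinearity vanishes to second order at space resonances. In $3d$ the space resonant set has a new component, made of all pairs of zonal frequencies of equal length, and this component crosses the others. We show that the symbol is nevertheless a quadratic form in the difference of the group velocities, with \emph{smooth} coefficients. This allows two integrations by parts with no cutoff near the resonant set (see \cite{PS} for this use of null forms).
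\item Integration by parts gains nothing for waves that start at distance $t$ from the origin. For these we use that each term of $u\cdot\nabla q$ carries a derivative $\partial_1$. The anisotropic linear estimates turn it into a power gain in time. As a result $\partial_tf\in L^1_tX$. This makes it enough to prove bilinear estimates for free waves, and no normal form is needed.
\item Up to terms that are integrable in time, the matrix $\nabla u$ is strictly triangular. An anisotropic energy then gives \eqref{eq:polylog}.
\end{enumerate}

\subsection{Notation}
We write $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$ and $\norm{\cdot}_p=\norm{\cdot}_{L^p(\R^3)}$. Implicit constants may depend on $\sigma,\sigma_0$ and on orders of differentiation.

\subsubsection{Localizations}
Frequencies $\lambda,\mu,\nu$ range over $2^{\mathbb Z}$, and $r,T,A,K$ over $\{1,2,4,\dots\}$. We set $\lambda_-=\min\{\lambda,1\}$ and $\lambda_+=\max\{\lambda,1\}$. Time is divided into $I_1=[0,2)$ and $I_T=[T,2T)$, $T\ge2$.

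Let $0\le\chi\le1$ be a smooth radial function (on $\R$ or $\R^3$) that equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$. Let $\varphi(x)=\chi(x)-\chi(2x)$ and
\[
P_\lambda=\varphi(D/\lambda),\qquad P_{\le\lambda}=\chi(D/\lambda),\qquad \chi_1=\chi,\qquad\chi_r=\varphi(\cdot/r)\quad(r\ge2).
\]
Fix a smooth $\bar\varphi$ supported in $\{\frac14\le|\xi|\le4\}$ with $\bar\varphi\varphi=\varphi$, and let $\bar P_\lambda=\bar\varphi(D/\lambda)$. By $P'_\lambda$ we denote any operator $a(D/\lambda)$ with $a$ in a fixed bounded subset of $C_c^\infty(\R^3\setminus\{0\})$.

\subsubsection{Multipliers}
In bilinear expressions $\eta,\zeta$ are the input frequencies and $\xi=\eta+\zeta$. For a symbol $b(\eta,\zeta)$ let
\[
\mathcal F\M_b(F,G)(\xi)=(2\pi)^{-3}\int b(\eta,\xi-\eta)\widehat F(\eta)\widehat G(\xi-\eta)\,d\eta.
\]
Given $\mu\le\nu$, we write $b\in\Sy$ if $b$ is supported where $\frac\mu4\le|\eta|\le4\mu$, $\frac\nu4\le|\zeta|\le4\nu$, and
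$|\partial_\eta^\alpha\partial_\zeta^{\alpha'}b|\lesssim\mu^{-|\alpha|}\nu^{-|\alpha'|}$ for all $\alpha,\alpha'$. Such symbols satisfy $\norm{\widehat b}_{L^1(\R^6)}\lesssim1$, so that
\begin{equation}\label{eq:holder}
\norm{\M_b(F,G)}_2\lesssim\norm{P'_\mu F}_{p_1}\norm{P'_\nu G}_{p_2},\qquad \tfrac1{p_1}+\tfrac1{p_2}=\tfrac12.
\end{equation}
The subclass $\Sy_1\subset\Sy$ consists of the symbols $\frac{\eta_1}{\mu}b'+\frac{\zeta_1}{\nu}b''$ with $b',b''\in\Sy$.

\section{Structure of the Equation}

Let $u[F]=(-\partial_2,\partial_1,0)\Delta^{-1}F$. Equation \eqref{eq:QG} reads $\partial_tq=i\Lambda q+\NL(q,q)$, with the symmetric bilinear form
\begin{equation}\label{eq:N}
\NL(F,G)=-\tfrac12\dv\big(u[F]G+u[G]F\big)=\M_\m(F,G).
\end{equation}
Its symbol is
\begin{equation}\label{eq:m}
\m(\eta,\zeta)=-\tfrac12(\eta\wedge\zeta)\big(|\eta|^{-2}-|\zeta|^{-2}\big),\qquad \eta\wedge\zeta:=\eta_1\zeta_2-\eta_2\zeta_1.
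\end{equation}
For a symbol $b$ we define the time dependent operator $\B_b(g,h)=e^{-it\Lambda}\M_b(e^{it\Lambda}g,e^{it\Lambda}h)$, that is
\begin{equation}\label{eq:B}
\mathcal F\B_b(g,h)(\xi)=(2\pi)^{-3}\int e^{it\Phi}\,b(\eta,\xi-\eta)\widehat g(\eta)\widehat h(\xi-\eta)\,d\eta,\qquad \Phi=\Lambda(\eta)+\Lambda(\xi-\eta)-\Lambda(\xi).
\end{equation}
We write $\Q_t$ for $\B_\m$ at time $t$. The profile $f=e^{-it\Lambda}q$ then solves $\partial_tf=\Q_t(f,f)$.

To be sure that the weighted norms below are finite, we first work with the truncated equation
\begin{equation}\label{eq:trunc}
\partial_tf=\Pi\Q_t(\Pi f,\Pi f),\qquad f(0)=q_0,\qquad \Pi:=P_{\le K}.
\end{equation}
The final bounds will be uniform in $K$. Since $\Lambda$ is odd, real data give real solutions.

\section{Norms and Outline of the Proof}

We fix the constants
\[
\theta=\min\{\tfrac18,\ \sigma-1,\ \tfrac32-\sigma\},\qquad\gamma=\frac{\theta}{16},\qquad\kappa=\frac{\gamma\theta}{8}.
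\]
The space $X$ consists of the $f\in L^2$ with finite norm
\[
\norm f_X=\sum_\lambda w(\lambda)\norm{P_\lambda f}_{Y_\lambda},\qquad
\norm F_{Y_\lambda}=\sum_{r}r^\sigma\norm{\chi_r(\lambda_-^2x)F}_2,\qquad w(\lambda)=\lambda^{-\gamma}+\lambda^6.
\]
The factor $\lambda_-^2$ accounts for the group speed $|\nabla\Lambda(\xi)|=|\xi|^{-2}$ of long waves.

Two elementary bounds will be used throughout. For $\rho\ge1$,
\begin{align}
\norm{\ip{\lambda_-^2x}^\sigma F}_2\lesssim\norm F_{Y_\lambda}&\lesssim_s\rho^\sigma\norm{\ip{\lambda_-^2x/\rho}^sF}_2,&&s>\sigma,\label{eq:Y}\\
\norm{\ip{\lambda_-^2x/\rho}^se^{it\Lambda}P'_\lambda F}_2&\lesssim\ip{t/\rho}^s\norm{\ip{\lambda_-^2x/\rho}^sF}_2,&&0\le s\le2,\ t\in\R.\label{eq:speed}
\end{align}
The first follows from the triangle inequality and $\sum_rr^\sigma\ip{r/\rho}^{-s}\lesssim\rho^\sigma$. For the second, note that
\[
\big|(\lambda_-^2\rho^{-1}\partial_\xi)^\alpha\big(e^{it\Lambda(\xi)}a(\xi/\lambda)\big)\big|\lesssim\ip{t/\rho}^{|\alpha|}.
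\]
Plancherel's theorem gives the cases $s=0,2$, and interpolation gives the others.

We call $g$ a \emph{$(\mu,r)$-packet} if $\norm g_2\le1$ and $g$ is supported in $\{|x|\le2r\mu_-^{-2}\}$. Normalizing the functions $\chi_r(\mu_-^2x)P_\mu f$, we obtain $(\mu,r)$-packets $g_{\mu,r}$ and numbers $c_{\mu,r}\ge0$ with
\begin{equation}\label{eq:atoms}
P_\mu f=\sum_rc_{\mu,r}\bar P_\mu g_{\mu,r},\qquad\sum_{\mu,r}w(\mu)r^\sigma c_{\mu,r}=\norm f_X.
\end{equation}
Further properties of $X$ are collected in Lemma \ref{lem:X}. Theorem \ref{thm:main} is a consequence of the following bootstrap statement.

\begin{theorem}\label{thm:boot}
Let $N$ be a sufficiently large integer. There is $\eps_1>0$, independent of $K$ and $T^*$, with the following property. Assume that $\norm{q_0}_X+\norm{q_0}_{H^N}\le\eps\le\eps_1$, and that $f\in C^1([0,T^*];X\cap H^N)$ solves \eqref{eq:trunc} with
\begin{equation}\label{eq:bootass}
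\norm{q_0}_X+\int_0^{T^*}\norm{\partial_\tau f}_X\,d\tau\le2\eps.
\end{equation}
Then for $0\le t\le T^*$, uniformly in $K$ and $T^*$,
\begin{equation}\label{eq:bootconc}
\norm{f(t)}_{H^N}\lesssim\eps\ip t,\qquad\int_t^{T^*}\norm{\partial_\tau f}_X\,d\tau\lesssim\eps^2\ip t^{-\kappa}.
\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:boot}}
By \eqref{eq:bootass} and Lemma \ref{lem:X} we have $\norm{\Pi f(t)}_X\lesssim\eps$. We proceed as follows.
\begin{enumerate}
\item (Dispersive decay) Corollary \ref{cor:decay} gives $\norm{\nabla\Delta^{-1}e^{it\Lambda}\Pi f(t)}_{W^{2,\infty}}\lesssim\eps\ip t^{-1}$.
\item (Energy estimate) Proposition \ref{prop:energy}(a) then gives $\norm{f(t)}_{H^N}\le\eps(1+t)^{C\eps}$. For small $\eps_1$ this implies the first bound in \eqref{eq:bootconc}.
\item (Weighted estimate) The second bound follows from the first and \eqref{eq:bootass} by Proposition \ref{prop:X}. Its proof uses the factorization of Section \ref{sec:geom} and the bilinear estimate of Section \ref{sec:bilin}.\qed
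\end{enumerate}

\subsection{Proof of Theorem \ref{thm:main}}
For large $N$, Lemma \ref{lem:X} gives $\norm{q_0}_X\lesssim\eps$. By Lemma \ref{lem:X} and Remark \ref{rem:ode}, \eqref{eq:trunc} is an ordinary differential equation in $X\cap H^N$ whose right hand side is continuous, and Lipschitz in $f$ on bounded sets. By Theorem \ref{thm:boot} and continuity, its solution $f^K$ is global and satisfies \eqref{eq:bootconc} with $T^*=\infty$.

Let $q^K=e^{it\Lambda}f^K$ and let $q$ be the solution of \eqref{eq:QG}. On a bounded time interval the $q^K$ are bounded in $H^N$. Since $\norm{u[F]}_\infty\lesssim\norm F_{H^1}$, they solve \eqref{eq:QG} up to an error of size $O(K^{-1})$ in $L^2$. Using $\norm{u[F]}_6\lesssim\norm F_2$ we obtain
\[
\tfrac{d}{dt}\norm{q^K-q}_2\lesssim\norm{\nabla q}_3\norm{q^K-q}_2+O(K^{-1}).
\]
Hence $f^K(t)\to f(t)=e^{-it\Lambda}q(t)$ in $L^2$. By lower semicontinuity of the $X$ norm,
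\begin{equation}\label{eq:cauchy}
\norm{f(t)}_X\lesssim\eps,\qquad\norm{f(t')-f(t)}_X\lesssim\eps^2\ip t^{-\kappa}\quad(0\le t\le t').
\end{equation}
Thus $f(t)$ converges in $X\subset H^6$ to some $f_\infty$, which proves (b). Corollary \ref{cor:decay} gives (a), and Proposition \ref{prop:energy}(b) then gives \eqref{eq:polylog}. Interpolating \eqref{eq:polylog} with \eqref{eq:cauchy}, for $0\le s<n$ and $T\le t\le2T$ we find
\[
\norm{f(t)-f(T)}_{H^s}\le C(n,q_0)\,T^{-\kappa(1-s/n)}\big(\log(e+T)\big)^{n^2+2n}.
\]
This is summable over dyadic $T$, so $f(t)\to f_\infty$ in $H^s$ and (c) follows.

Finally, by Corollary \ref{cor:decay} and \eqref{eq:cauchy}, replacing $f(t)$ by $f_\infty$ changes $t\partial^\alpha\psi$ by $O(\eps^2\ip t^{-\kappa})$ in $L^\infty$. So (d) follows from Lemma \ref{lem:wake} and the bound $\norm{f_\infty-q_0}_X\lesssim\eps^2$.\qed

\section{Linear Decay}

The following proposition contains the dispersive bounds that we need. The improvements due to $\partial_1$ are \eqref{eq:L2} and the second bound in \eqref{eq:L4}.

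\begin{proposition}\label{prop:lin}
Let $g$ be a $(\mu,r)$-packet and $G(t)=e^{it\Lambda}P'_\mu g$. Then for $t\ge0$
\begin{align}
\norm{G(t)}_\infty&\lesssim\mu^{3/2}\mu_+^3\,r\ip t^{-1},\label{eq:L1}\\
\norm{\mu^{-1}\partial_1G(t)}_\infty&\lesssim\mu^{3/2}\mu_+^3\,r^\sigma\ip t^{-\sigma},\label{eq:L2}\\
\norm{G(t)}_4&\lesssim\mu_+^3\,r\ip t^{-3/4}\log(2+t).\label{eq:L3}
\end{align}
Moreover,
\begin{equation}\label{eq:L4}
\norm G_{L^4_tL^4_x}\lesssim\mu,\qquad\norm{\mu^{-1}\partial_1G}_{L^{8/3}_tL^4_x}\lesssim\mu^{9/8}.
\end{equation}
\end{proposition}

We use two standard facts. The first is the stationary phase bound \cite[Chapter VIII]{Ste}: if $a\in C_c^\infty(\R^d)$, and $\phi$ is real and smooth with $|\det\nabla^2\phi|\ge c$ on the $c$-neighborhood of $\operatorname{supp}a$, then
\begin{equation}\label{eq:SP}
\sup_{y\in\R^d}\Big|\int e^{i(\tau\phi(z)+y\cdot z)}a(z)\,dz\Big|\le C|\tau|^{-d/2}.
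\end{equation}
Here $C$ depends only on $c$, the diameter of $\operatorname{supp}a$, and bounds for finitely many derivatives of $a$ and $\phi$ on that neighborhood. The second is the Strichartz estimate \cite[Theorem 1.2]{KT}: if $\norm{U(t)}_{L^2\to L^2}\lesssim1$ and $\norm{U(t)U(t')^*}_{L^1\to L^\infty}\lesssim|t-t'|^{-d}$ with $0<d<2$, then $U$ maps $L^2$ boundedly to $L^{4/d}_tL^4_x$.

\begin{proof}[Proof of Proposition \ref{prop:lin}]
In Steps 1--3 we take $\mu=1$ and $P'_1=a(D)$.

\textbf{Step 1: Kernel bounds.} In the variables $(\xi_1,s)$, $s=|\xi'|$, we have $\Lambda=\operatorname{Re}(\xi_1+is)^{-1}$. Its Hessian determinant in these two variables is $-4|\xi|^{-6}$. The remaining eigenvalue of the $3d$ Hessian is $s^{-1}\partial_s\Lambda=-2\xi_1|\xi|^{-4}$. Therefore $\det\nabla^2\Lambda=8\xi_1|\xi|^{-10}$.

For dyadic $\delta\lesssim1$ substitute $\xi_1=\delta z$. Then $t\Lambda=t\delta\,\phi_\delta$, where $\phi_\delta(z,\xi')=z/(\delta^2z^2+|\xi'|^2)$. On the set where $|z|\sim|\xi|\sim1$, the derivatives of $\phi_\delta$ are bounded uniformly in $\delta$, and $\det\nabla^2\phi_\delta=8z|\xi|^{-10}$. So \eqref{eq:SP} gives
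\begin{equation}\label{eq:kernel}
\norm{e^{it\Lambda}a(D)\varphi(D_1/\delta)}_{L^1\to L^\infty}\lesssim\min\{\delta,\ |t|^{-3/2}\delta^{-1/2}\}.
\end{equation}
An additional derivative $\partial_1$ multiplies this bound by $\delta$. Summing over $\delta$,
\begin{equation}\label{eq:kernel2}
\norm{e^{it\Lambda}a(D)}_{L^1\to L^\infty}\lesssim|t|^{-1},\qquad\norm{\partial_1e^{it\Lambda}a(D)}_{L^1\to L^\infty}\lesssim|t|^{-3/2}.
\end{equation}
Applied to the symbols $|a|^2$ and $\xi_1|a|^2$ respectively, these bounds and the Strichartz estimate give \eqref{eq:L4}. Since $\norm g_1\lesssim r^{3/2}$, \eqref{eq:kernel2} and Bernstein's inequality also give
\begin{equation}\label{eq:u2}
\norm{\partial_1G(t)}_\infty\lesssim\min\{1,(r/t)^{3/2}\}\le(r/t)^\sigma.
\end{equation}

\textbf{Step 2: Decay in $L^\infty$.} We claim that
\begin{equation}\label{eq:u1}
\norm{G(t)}_\infty\lesssim r/t.
\end{equation}
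If $|\xi_1|\gtrsim1$ on the support of $a$, then \eqref{eq:kernel} gives the bound $\min\{1,(r/t)^{3/2}\}\le r/t$. By a partition of unity we may thus assume that $|\xi'|\gtrsim1$ on this support. For $\omega\in\mathbb S^1$ and $s>0$ let $H_\omega(\xi_1,s)=s\,(a\widehat g)(\xi_1,s\omega)$. These functions are supported in a fixed compact subset of $\{s>0\}$, and
\[
G(t,x)=(2\pi)^{-3}\int_{\mathbb S^1}\iint e^{i(t\Lambda+x_1\xi_1+sx'\cdot\omega)}H_\omega(\xi_1,s)\,d\xi_1\,ds\,d\omega.
\]
Insert a fixed cutoff equal to $1$ on this compact set, write $H_\omega$ as a Fourier integral, and apply \eqref{eq:SP} with $d=2$. With the Cauchy--Schwarz inequality, the inner integral is bounded by
\[
Ct^{-1}\norm{\widehat{H_\omega}}_{L^1(\R^2)}\lesssim t^{-1}r\big(\norm{H_\omega}_{L^2(\R^2)}+r^{-2}\norm{\nabla^2H_\omega}_{L^2(\R^2)}\big).
\]
The $L^2(\mathbb S^1)$ norm of the last bracket is at most $C\sum_{|\alpha|\le2}r^{-|\alpha|}\norm{x^\alpha g}_2\lesssim1$. This proves \eqref{eq:u1}.

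\textbf{Step 3: Decay in $L^4$.} We claim that
\begin{equation}\label{eq:u3}
\norm{G(t)}_4\lesssim rt^{-3/4}\log(2+t).
\end{equation}
For $t\le1$ this is Bernstein's inequality. For $t\ge1$ choose a dyadic $\delta_*\sim t^{-1}$. Let $Z_{\delta_*}=\chi(D_1/\delta_*)$ and $Z_\delta=\varphi(D_1/\delta)$ for $\delta>\delta_*$. Each operator $e^{it\Lambda}a(D)Z_\delta$ maps $L^1$ to $L^\infty$ with norm $O(t^{-3/2}\delta^{-1/2})$, by \eqref{eq:kernel} or, for $\delta=\delta_*$, by the size of the support of its symbol. By interpolation with $L^2$ it maps $L^{4/3}$ to $L^4$ with norm $O(t^{-3/4}\delta^{-1/4})$. Now $Z_\delta=Z_\delta\chi(D_1/(2\delta))$, and Young's inequality in $x_1$ followed by H\"older's inequality gives
\[
\norm{\chi(D_1/(2\delta))g}_{4/3}\lesssim\delta^{1/4}\norm g_{L^{4/3}_{x'}L^1_{x_1}}\lesssim\delta^{1/4}r.
\]
Each of the $O(\log(2+t))$ values of $\delta$ thus contributes $O(rt^{-3/4})$, which proves \eqref{eq:u3}.

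\textbf{Step 4: Scaling.} For general $\mu$ write $g(x)=\mu^{3/2}\tilde g(\mu x)$. Then $\tilde g$ is a $(1,\tilde r)$-packet with $\tilde r=\mu^{-1}\mu_+^2r\ge1$, and
\[
G(t,x)=\mu^{3/2}\big(e^{i(t/\mu)\Lambda}P'_1\tilde g\big)(\mu x).
\]
The $L^{p_1}_tL^{p_2}_x$ norm gains the factor $\mu^{\frac32-\frac3{p_2}+\frac1{p_1}}$, which gives \eqref{eq:L4}. For $t\ge1$, \eqref{eq:u1}, \eqref{eq:u2} and \eqref{eq:u3} give the respective bounds
\[
\mu^{3/2}\mu_+^2r/t,\qquad\mu^{3/2}(\mu_+^2r/t)^\sigma,\qquad\mu^{1/2}\mu_+^2rt^{-3/4}\log(2+t/\mu).
\]
These imply \eqref{eq:L1}--\eqref{eq:L3}. For $t\le1$ we use Bernstein's inequality.
\end{proof}

\begin{corollary}\label{cor:decay}
For $f\in X$ and $t\ge0$,
\[
\norm{\nabla\Delta^{-1}e^{it\Lambda}f}_{W^{2,\infty}}\lesssim\ip t^{-1}\norm f_X,\qquad
\norm{\partial_1\Delta^{-1}e^{it\Lambda}f}_{W^{2,\infty}}\lesssim\ip t^{-\sigma}\norm f_X.
\]
\end{corollary}

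\begin{proof}
Apply \eqref{eq:L1} and \eqref{eq:L2} to each term of \eqref{eq:atoms}, and note that $\mu^{-1}\mu_+^2\cdot\mu^{3/2}\mu_+^3\le w(\mu)$.
\end{proof}

\begin{lemma}\label{lem:wake}
For $k>0$ the map $\Psi_k$ is bounded from $X$ to $W^{3,\infty}$. For $f\in X$ and $1\le|\alpha|\le3$, locally uniformly in $x$,
\[
\lim_{t\to\infty}t\,(\partial^\alpha\Delta^{-1}e^{it\Lambda}f)(x-tk^{-2}e_1)=\partial^\alpha\Psi_k[f](x).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Y}, the $X$ norm controls $\widehat f$ in $H^\sigma_{loc}(\R^3\setminus\{0\})$. Since $\sigma>1$, it controls the $L^2$ trace of $\widehat f$ on the circle $\mathcal C=\{\xi_1=0,\ |\xi|=k\}$. This proves the first claim.

By this bound, Corollary \ref{cor:decay} and Lemma \ref{lem:X}, it is enough to compute the limit when $\widehat f\in C_c^\infty(\R^3\setminus\{0\})$. With $v=|\xi|^{-2}-k^{-2}$, the quantity in question is
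\[
-(2\pi)^{-3}\,t\int e^{it\xi_1v}e^{ix\cdot\xi}(i\xi)^\alpha|\xi|^{-2}\widehat f(\xi)\,d\xi.
\]
The gradient of $\xi_1v$ is $(v-2\xi_1^2|\xi|^{-4},-2\xi_1\xi'|\xi|^{-4})$, which vanishes exactly on $\mathcal C$. Up to a rapidly decaying error we may localize near $\mathcal C$. There $(\xi_1,v,\omega)$, with $\omega=\xi'/|\xi'|$, are coordinates, and $d\xi=\frac12|\xi|^4d\xi_1\,dv\,d\omega$. The claim follows because $t\iint e^{it\xi_1v}a(\xi_1,v)\,d\xi_1dv\to2\pi a(0,0)$, uniformly for $a$ in bounded subsets of $C_c^\infty(\R^2)$.
\end{proof}

\section{Energy Estimates}

\begin{proposition}\label{prop:energy}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Solutions of \eqref{eq:trunc} satisfy
\[
\tfrac d{dt}\norm f_{H^N}\lesssim\norm{\nabla\Delta^{-1}e^{it\Lambda}\Pi f}_{W^{2,\infty}}\norm f_{H^N}.
\]
\item If $q\in C([0,\infty);H^n)$ solves \eqref{eq:QG} and satisfies \eqref{eq:maindecay} with $\eps\le1$, then \eqref{eq:polylog} holds.
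\end{enumerate}
\end{proposition}

\begin{proof}
Let $u=u[q]$, $\psi=\Delta^{-1}q$ and $|\alpha|=n\ge1$. The Leibniz rule gives
\begin{equation}\label{eq:comm}
\partial^\alpha(u\cdot\nabla q)=u\cdot\nabla\partial^\alpha q+\sum_{j=1}^3\alpha_j\big(\partial_ju_1\,\partial_1+\partial_ju_2\,\partial_2\big)\partial^{\alpha-e_j}q+\mathcal R_\alpha.
\end{equation}
Here $\mathcal R_\alpha=0$ if $n=1$. Otherwise $\mathcal R_\alpha$ is a sum of products of derivatives of $\nabla^2u$ and $\nabla q$, of total order $n-2$. By the Gagliardo--Nirenberg inequalities,
\[
\norm{\mathcal R_\alpha}_2\lesssim\norm{\nabla^2u}_\infty\norm{\nabla^{n-1}q}_2+\norm{\nabla q}_\infty\norm{\nabla^nu}_2\lesssim\norm{\nabla^3\psi}_\infty\norm q_{H^{n-1}}.
\]
The operators $i\Lambda$ and $u\cdot\nabla$ are antisymmetric, and $\Pi$ is symmetric. Hence (a) follows from \eqref{eq:comm} applied to $e^{it\Lambda}\Pi f$.

For (b), note that $\nabla u_2$ and $\partial_1u_1=-\partial_2u_2$ are $O(\ip t^{-\sigma})$. The only other coefficients in the sum in \eqref{eq:comm} are $\partial_2u_1$ and $\partial_3u_1$, and they multiply derivatives that contain one more $\partial_1$ than $\partial^\alpha$ does. Therefore
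\[
\tfrac d{dt}\norm{\partial^\alpha q}_2\lesssim\ip t^{-\sigma}\norm{\nabla^nq}_2+\ip t^{-1}\sum_{|\alpha'|=n,\ \alpha'_1=\alpha_1+1}\norm{\partial^{\alpha'}q}_2+\ip t^{-1}\norm q_{H^{n-1}}.
\]
Let $\ell=\log(e+t)$ and $\mathcal E_n=\sum_{|\alpha|=n}\ell^{2(\alpha_1-n)}\norm{\partial^\alpha q}_2$. The weights are nonincreasing in time, so
\[
\tfrac d{dt}\mathcal E_n\lesssim\big(\ip t^{-\sigma}\ell^{2n}+\ip t^{-1}\ell^{-2}\big)\mathcal E_n+\ip t^{-1}\norm q_{H^{n-1}}.
\]
The coefficient of $\mathcal E_n$ is integrable on $[0,\infty)$. If $\norm q_{H^{n-1}}\lesssim\ell^{c}\norm{q_0}_{H^{n-1}}$, then Gr\"onwall's inequality gives $\mathcal E_n\lesssim\ell^{c+1}\norm{q_0}_{H^n}$, and so $\norm q_{H^n}\lesssim\ell^{c+2n+1}\norm{q_0}_{H^n}$. Since $\norm q_2$ is conserved, \eqref{eq:polylog} follows by induction.
\end{proof}

\section{The Geometry of the Phase and the Null Structure}\label{sec:geom}

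The gradient in $\eta$ of the phase in \eqref{eq:B} is
\[
\Gamma(\eta,\zeta):=\nabla\Lambda(\eta)-\nabla\Lambda(\zeta),\qquad\text{where}\quad\nabla\Lambda(\eta)=|\eta|^{-2}e_1-2|\eta|^{-4}\eta_1\eta.
\]
It vanishes when $\eta=\pm\zeta$, and also when $\eta_1=\zeta_1=0$ and $|\eta|=|\zeta|$. Although these sets intersect, both factors of $\m$ are smooth linear combinations of the components of $\Gamma$.

\begin{lemma}\label{lem:null}
For $\eta,\zeta\neq0$ let $E=|\eta|^{-2}+|\zeta|^{-2}$ and
\[
V=\frac{(\eta\cdot\zeta)e_2-\zeta_2\eta-\eta_2\zeta}{E},\qquad W=\frac{\nabla\Lambda(\eta)+\nabla\Lambda(\zeta)}{E}.
\]
Then $\eta\wedge\zeta=\Gamma\cdot V$ and $|\eta|^{-2}-|\zeta|^{-2}=\Gamma\cdot W$. In particular $\m=-\frac12(\Gamma\cdot V)(\Gamma\cdot W)$.
\end{lemma}

\begin{proof}
Since $|\nabla\Lambda(\eta)|=|\eta|^{-2}$, we have $E\,\Gamma\cdot W=|\eta|^{-4}-|\zeta|^{-4}$, which is the second identity. For the first, let $y=\eta/|\eta|^2$ and $z=\zeta/|\zeta|^2$. Then $E=|y|^2+|z|^2$ and $\Gamma=(|y|^2-|z|^2)e_1-2y_1y+2z_1z$. Hence
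\[
\Gamma\cdot y=-Ey_1+2z_1(y\cdot z),\qquad\Gamma\cdot z=Ez_1-2y_1(y\cdot z),\qquad\Gamma_2=2(z_1z_2-y_1y_2).
\]
It follows that
\[
(y\cdot z)\Gamma_2-z_2(\Gamma\cdot y)-y_2(\Gamma\cdot z)=E(y_1z_2-y_2z_1).
\]
Multiplying by $|\eta|^2|\zeta|^2/E$ gives the claim.
\end{proof}

\begin{corollary}\label{cor:symb}
Let $\mu\le\nu$ and $\m_{\mu\nu}=\m\,\bar\varphi(\eta/\mu)\bar\varphi(\zeta/\nu)$. Then:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\frac\mu\nu\m_{\mu\nu}\in\Sy_1$.
\item $\frac\mu\nu\m_{\mu\nu}=\mu^2\Gamma\cdot a$, where each component $a_j$ belongs to $\Sy_1$ and has the form $a_j=\mu^2\Gamma\cdot a^{(j)}$ with $a^{(j)}\in\Sy^3$.
\item $\m_{\mu\nu}=\mu^{-1}(\xi_1b_1+\xi_2b_2)$ with $b_1,b_2\in\Sy$.
\end{enumerate}
\end{corollary}

\begin{proof}
On the relevant support $\mu^2E\sim1$. Multiplication by $\mu^2(|\eta|^{-2}-|\zeta|^{-2})$, or by a component of $W$ or of $\mu^{-3}\nu^{-1}V$, therefore preserves $\Sy$ and $\Sy_1$. Let $\phi=\bar\varphi(\eta/\mu)\bar\varphi(\zeta/\nu)$. Since $(\mu\nu)^{-1}(\eta\wedge\zeta)\phi\in\Sy_1$, (a) follows from \eqref{eq:m}. For (b), use Lemma \ref{lem:null} and take
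\[
a=-\frac{\eta\wedge\zeta}{2\mu\nu}\,\phi\,W,\qquad a^{(j)}=-\frac{W_j}{2\mu^3\nu}\,\phi\,V.
\]
Finally, (c) follows from $\eta\wedge\zeta=\eta_1\xi_2-\eta_2\xi_1$.
\end{proof}

\section{A Bilinear Estimate for Free Waves}\label{sec:bilin}

This section proves the main estimate of the paper.

\begin{proposition}\label{prop:bilin}
There is an absolute constant $C_0$ such that for all $A,T\ge1$ and all time independent $f_1,f_2\in X$,
\[
\int_{I_T}\norm{\Q_t(P_{\le A}f_1,P_{\le A}f_2)}_X\,dt\lesssim A^{C_0}T^{-2\kappa}\norm{f_1}_X\norm{f_2}_X.
\]
\end{proposition}

By \eqref{eq:atoms} and the symmetry of $\Q_t$, we need to estimate $\Q_t(\bar P_\mu g,\bar P_\nu h)=\B_{\m_{\mu\nu}}(g,h)$, where
\[
\mu\le\nu\le A,\qquad g\text{ is a $(\mu,r_1)$-packet},\qquad h\text{ is a $(\nu,r_2)$-packet}.
\]
Only output frequencies $\lambda\le16\nu$ occur. For such $\lambda$ we set
\[
r=\min\{r_1,r_2\},\qquad R=\max\{r_1,r_2\},\qquad\rho=T+R,\qquad
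[F]_\lambda=\int_{I_T}\norm{\ip{\lambda_-^2x/\rho}^2P_\lambda F(t)}_2\,dt.
\]
By \eqref{eq:Y},
\begin{equation}\label{eq:reduce}
\int_{I_T}\norm{P_\lambda F(t)}_{Y_\lambda}\,dt\lesssim\rho^\sigma[F]_\lambda.
\end{equation}
In this section, $\lessapprox$ denotes $\lesssim$ up to a factor $A^C\log^2(2+T)$, with $C$ an absolute constant.

\subsection{Estimates without integration by parts}

\begin{lemma}\label{lem:holder}
In the above setting,
\begin{align}
[\B_b(g,h)]_\lambda&\lessapprox\mu r&&\text{for }b\in\Sy,\label{eq:H1}\\
[\B_b(g,h)]_\lambda&\lessapprox rR\,T^{-1/2}&&\text{for }b\in\Sy,\label{eq:H2}\\
[\B_b(g,h)]_\lambda&\lessapprox r^\sigma T^{-\theta}&&\text{for }b\in\Sy_1.\label{eq:H3}
\end{align}
\end{lemma}

\begin{proof}
We first prove these bounds for the unweighted quantity
\[
J=\int_{I_T}\norm{\M_b(e^{it\Lambda}g,e^{it\Lambda}h)}_2\,dt,
\]
using \eqref{eq:holder} and Proposition \ref{prop:lin}. Note that $\ip t\sim T$ on $I_T$.

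If $r=r_1$, we place the first factor in $L^\infty_x$ and the second in $L^2_x$. By \eqref{eq:L1}, $J\lessapprox\mu^{3/2}r\lessapprox\mu r$. If $r=r_2$, we place the first factor in $L^4_tL^4_x$ and the second in $L^{4/3}_tL^4_x$. By \eqref{eq:L4} and \eqref{eq:L3}, $J\lessapprox\mu\cdot T^{3/4}\cdot rT^{-3/4}$. This gives \eqref{eq:H1}. Using \eqref{eq:L3} for both factors gives \eqref{eq:H2}.

For \eqref{eq:H3} we may assume that the symbol is in $\Sy$ and that one of the factors carries a normalized derivative, $\mu^{-1}\partial_1$ or $\nu^{-1}\partial_1$ respectively. If this factor has parameter $r$, we place it in $L^\infty_x$, and \eqref{eq:L2} gives $J\lessapprox r^\sigma T^{1-\sigma}$. Otherwise we place it in $L^{8/3}_tL^4_x$, and the factor with parameter $r$ in $L^{8/5}_tL^4_x$. Then \eqref{eq:L4} and \eqref{eq:L3} give $J\lessapprox T^{5/8}\cdot rT^{-3/4}=rT^{-1/8}$. Both bounds are at most $r^\sigma T^{-\theta}$.

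We now include the weight. Since $t\le2\rho$, \eqref{eq:speed} removes the operator $e^{-it\Lambda}P_\lambda$. By Plancherel's theorem it remains to apply at most two derivatives $\lambda_-^2\rho^{-1}\partial_{\xi_j}$ to
\[
\int b(\eta,\xi-\eta)\,e^{it\Lambda(\eta)}\widehat g(\eta)\,e^{it\Lambda(\xi-\eta)}\widehat h(\xi-\eta)\,d\eta.
\]
Recall that $\lambda\lesssim\nu$. Each derivative has one of three effects.
\begin{itemize}[leftmargin=*]
\item On the exponential, it multiplies $b$ by $it\rho^{-1}\lambda_-^2\partial_j\Lambda(\zeta)$. This preserves $\Sy$ and $\Sy_1$.
\item On $\widehat h$, it replaces $h$ by $-i\lambda_-^2\rho^{-1}x_jh$. This is a bounded multiple of a $(\nu,r_2)$-packet.
\item On $b$, it produces $T^{-1}$ times a symbol in $\Sy$, because $\lambda_-^2\rho^{-1}\nu^{-1}\lesssim T^{-1}$.
\end{itemize}
So \eqref{eq:H1} and \eqref{eq:H2} follow from their unweighted versions. The same is true of \eqref{eq:H3}, except for the terms in which a derivative falls on the symbol. By the unweighted form of \eqref{eq:H1}, those are $\lessapprox T^{-1}\mu r\lessapprox r^\sigma T^{-\theta}$.
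\end{proof}

\begin{remark}\label{rem:ode}
With Bernstein's inequality in place of \eqref{eq:L1}, the same argument gives the bound $\norm{\ip{\lambda_-^2x/\rho}^2P_\lambda\B_b(g,h)}_2\lesssim\mu^{3/2}$ at each $t\in I_T$. By Corollary \ref{cor:symb}(c) and \eqref{eq:speed}, the corresponding bound for $\m_{\mu\nu}$ is $\lambda\mu^{1/2}$. Taking $t=0$ and summing with \eqref{eq:Y} and \eqref{eq:atoms}, we see that $\NL(P_{\le A}\,\cdot,P_{\le A}\,\cdot)$ is a bounded bilinear map on $X$ for each $A$.
\end{remark}

\subsection{Two integrations by parts}

\begin{lemma}\label{lem:packet}
In the above setting,
\begin{equation}\label{eq:packet}
\rho^\sigma[\B_{\m_{\mu\nu}}(g,h)]_\lambda\lessapprox(r_1r_2)^\sigma\min\Big\{1,\ \frac\nu\mu T^{-\theta/2},\ \lambda T^{3/2}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:speed} we have $[\partial_jF]_\lambda\lesssim\lambda[F]_\lambda$. Corollary \ref{cor:symb}(c) and \eqref{eq:H1} thus give $[\B_{\m_{\mu\nu}}(g,h)]_\lambda\lessapprox\lambda r$. Since $\rho^\sigma\lesssim T^{3/2}R^\sigma$, the third bound follows. For the other two we distinguish two cases.

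\textbf{Case 1: $R\ge T$.} Here $\rho\lesssim R$. By Corollary \ref{cor:symb}(a), \eqref{eq:H1} and \eqref{eq:H3},
\[
\rho^\sigma[\B_{\m_{\mu\nu}}(g,h)]_\lambda\lessapprox R^\sigma\frac\nu\mu\min\{\mu r,\ r^\sigma T^{-\theta}\}.
\]
This suffices, since $\nu\le A$.

\textbf{Case 2: $R<T$.} Here $T\ge2$ and $\rho\sim t\sim T$. For any $a\in\Sy^3$ we can integrate by parts in \eqref{eq:B}, using $e^{it\Phi}\Gamma=(it)^{-1}\nabla_\eta e^{it\Phi}$. This gives
\begin{equation}\label{eq:ibp}
\B_{\mu^2\Gamma\cdot a}(g,h)=\frac\mu t\,\B_{b}(g,h)+\frac1t\sum_{j=1}^3\Big(\B_{a_j}(\mu^2x_jg,h)-\B_{a_j}(g,\mu^2x_jh)\Big),
\end{equation}
where $b=i\mu(\dv_\eta a-\dv_\zeta a)\in\Sy$. After division by $2A^2R$, the functions $\mu^2x_jg$ and $\mu^2x_jh$ are packets with the same parameters as $g$ and $h$.

Apply \eqref{eq:ibp} with the symbol $a$ of Corollary \ref{cor:symb}(b), and use \eqref{eq:H2} for the first term. We obtain
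\begin{equation}\label{eq:once}
\rho^\sigma[\B_{\m_{\mu\nu}}(g,h)]_\lambda\lesssim A^C\Big(rR\,T^{\sigma-3/2}\log^2(2+T)+\frac\nu\mu RT^{\sigma-1}L\Big),\qquad L:=\sup[\B_{a_j}(g',h')]_\lambda.
\end{equation}
The supremum is over $j$, all $(\mu,r_1)$-packets $g'$ and all $(\nu,r_2)$-packets $h'$. The first term in \eqref{eq:once} is $\lessapprox(r_1r_2)^\sigma T^{-\theta}$, which is acceptable for both bounds.

We estimate $L$ in two ways. Since $a_j=\mu^2\Gamma\cdot a^{(j)}$, we can apply \eqref{eq:ibp} again, followed by \eqref{eq:H1}. Since $a_j\in\Sy_1$, we can also apply \eqref{eq:H3} directly. The results are
\[
L\lessapprox\mu r\frac RT\qquad\text{and}\qquad L\lessapprox r^\sigma T^{-\theta}.
\]
By the first of these,
\[
\frac\nu\mu RT^{\sigma-1}L\lessapprox rR^\sigma(R/T)^{2-\sigma}\le(r_1r_2)^\sigma.
\]
Their geometric mean with exponents $\sigma-1$ and $2-\sigma\ge\frac12$ gives $L\lessapprox r^\sigma(R/T)^{\sigma-1}T^{-\theta/2}$. Hence also
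\[
\frac\nu\mu RT^{\sigma-1}L\lessapprox\frac\nu\mu(r_1r_2)^\sigma T^{-\theta/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:bilin}}
Let $n_\lambda$ be the minimum in \eqref{eq:packet}. We claim that
\begin{equation}\label{eq:sum}
\sum_{\lambda}w(\lambda)n_\lambda\lesssim A^6\,w(\mu)w(\nu)\,T^{-\gamma\theta/2},
\end{equation}
where the sum is over those $\lambda$ for which $P_\lambda\B_{\m_{\mu\nu}}$ is not zero.

There are $O(1)$ terms with $\nu/16\le\lambda\le16\nu$. For these $w(\lambda)\sim w(\nu)$, and
\[
n_\lambda\le\Big(\frac\nu\mu T^{-\theta/2}\Big)^\gamma\le A\,w(\mu)T^{-\gamma\theta/2}.
\]
Terms with $\lambda<\nu/16$ occur only if $\mu\sim\nu$. Among them, those with $\lambda\ge T^{-4}$ contribute at most $C(T^{4\gamma}+A^6)T^{-\theta/2}\lesssim A^6T^{-\theta/4}$. The others contribute at most $C\sum_{\lambda<T^{-4}}\lambda^{1-\gamma}T^{3/2}\lesssim T^{-2}$. Since $w\ge1$, this proves \eqref{eq:sum}.

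Recall that $\gamma\theta/2=4\kappa$. By \eqref{eq:reduce}, \eqref{eq:packet} and \eqref{eq:sum},
\[
\int_{I_T}\norm{\Q_t(\bar P_\mu g,\bar P_\nu h)}_X\,dt\lesssim A^{C_0}T^{-2\kappa}\cdot w(\mu)r_1^\sigma\cdot w(\nu)r_2^\sigma.
\]
The proposition follows by summing over the decompositions \eqref{eq:atoms} of $f_1$ and $f_2$.\qed

\section{Propagation of the $X$ Norm}

Fix $N_0\ge C_0/\kappa$ and assume that $N\ge84+72N_0$.

\begin{proposition}\label{prop:X}
Let $f\in C^1([0,T^*];X\cap H^N)$ solve \eqref{eq:trunc}. Assume \eqref{eq:bootass} and $\norm{f(t)}_{H^N}\lesssim\eps\ip t$. Then for every dyadic $T\ge1$,
\[
\int_{I_T\cap[0,T^*]}\norm{\partial_tf}_X\,dt\lesssim\eps^2T^{-\kappa}.
\]
\end{proposition}

Given $T$, let $A$ be the largest dyadic number with $A\le T^{1/N_0}$. For $t\in I_T$ we split
\[
\Q_t=\Q^{lo}_t+\Q^{hi}_t,\qquad\Q_t^{lo}(f_1,f_2):=\Q_t(P_{\le A}f_1,P_{\le A}f_2).
\]
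The high frequency part loses a derivative. We recover it from the $H^N$ norm, after moving part of the weight onto the factor of lower frequency.

\begin{lemma}\label{lem:high}
If $t\in I_T$, $\norm F_X\le1$ and $\norm F_{H^N}\le T$, then $\norm{\Q_t^{hi}(F,F)}_X\lesssim T^{-2}$.
\end{lemma}

\begin{proof}
Let $q^\mu=e^{it\Lambda}P_\mu F$ and $u^\mu=u[q^\mu]$. By \eqref{eq:N}, $\Q_t^{hi}(F,F)$ is a sum, with bounded coefficients, of the terms
\[
e^{-it\Lambda}\dv H_{\mu\nu},\qquad H_{\mu\nu}=u^\mu q^\nu+u^\nu q^\mu,\qquad\mu\le\nu,\quad\nu>T^{1/N_0}.
\]
By \eqref{eq:Y} and \eqref{eq:speed} with $\rho=1$ and $s=\sigma+\frac18$,
\begin{align*}
\norm{e^{-it\Lambda}\dv H_{\mu\nu}}_X&\lesssim\sum_{\lambda\lesssim\nu}w(\lambda)\lambda\,T^2\norm{\ip x^{\sigma+1/8}H_{\mu\nu}}_2\\
&\lesssim\nu^7T^2\norm{\ip x^{1/4}(u^\mu,q^\mu)}_\infty\norm{\ip x^{\sigma-1/8}(u^\nu,q^\nu)}_2.
\end{align*}

For the first norm we use $\ip x^{1/4}\le\mu_-^{-1/2}\ip{\mu_-^2x}^{1/4}$ and the weighted Bernstein inequality
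\[
\norm{\ip{\mu_-^2x}^{1/4}P'_\mu G}_\infty\lesssim\mu^{3/2}\norm{\ip{\mu_-^2x}^{1/4}G}_2,
\]
which follows from Cauchy--Schwarz and the decay of the kernel of $P'_\mu$. Together with \eqref{eq:speed} and \eqref{eq:Y}, these give
\[
\sum_\mu\norm{\ip x^{1/4}(u^\mu,q^\mu)}_\infty\lesssim T^{1/4}\sum_\mu\mu_-^{-3/2}\mu^{3/2}\norm{P_\mu F}_{Y_\mu}\lesssim T^{1/4}.
\]
For the second norm recall that $\nu>1$, and let $\vartheta=\frac1{8\sigma}\in(\frac1{12},\frac18)$. By \eqref{eq:speed} and H\"older's inequality,
\[
\norm{\ip x^{\sigma-1/8}(u^\nu,q^\nu)}_2\lesssim T^{3/2}\norm{\ip x^\sigma P_\nu F}_2^{1-\vartheta}\norm{P_\nu F}_2^\vartheta\lesssim T^{13/8}\nu^{-N/12}.
\]
Altogether,
\[
\norm{\Q_t^{hi}(F,F)}_X\lesssim T^4\sum_{\nu>T^{1/N_0}}\nu^{7-N/12}\lesssim T^{-2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:X}]
Let $I=I_T\cap[0,T^*]$. Since $\Pi$ is bounded on $X$ and on $H^N$ uniformly in $K$, it suffices to estimate $\Q_t(\Pi f,\Pi f)$ in $L^1(I;X)$. By Lemma \ref{lem:high}, the contribution of $\Q_t^{hi}$ is $O(\eps^2T^{-1})$.

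For $\Q_t^{lo}$ we use an elementary form of the transference principle (compare \cite{HHK}). Let $\mathfrak n$ be the sum of the unit mass at $0$ and Lebesgue measure on $(0,T^*]$. Let $F(0)=\Pi q_0$ and $F(\tau)=\Pi\partial_\tau f(\tau)$ for $\tau>0$. Then, by \eqref{eq:bootass},
\[
\Pi f(t)=\int_{[0,t]}F(\tau)\,d\mathfrak n(\tau),\qquad\int\norm{F(\tau)}_X\,d\mathfrak n(\tau)\lesssim\eps.
\]
By bilinearity, Tonelli's theorem and Proposition \ref{prop:bilin},
\[
\int_I\norm{\Q_t^{lo}(\Pi f(t),\Pi f(t))}_X\,dt\le\iint\int_{I_T}\norm{\Q_t^{lo}(F(\tau),F(\tau'))}_X\,dt\,d\mathfrak n(\tau)\,d\mathfrak n(\tau')\lesssim\eps^2A^{C_0}T^{-2\kappa}.
\]
Since $A^{C_0}\le T^\kappa$, the proof is complete.
\end{proof}

\appendix
\section{Properties of the Space $X$}

\begin{lemma}\label{lem:X}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $X$ is a Banach space that embeds in $H^6$, and its norm is lower semicontinuous under convergence in $L^2$.
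\item The functions with Fourier transform in $C_c^\infty(\R^3\setminus\{0\})$ are dense in $X$. The operators $P_{\le K}$ are bounded on $X$ uniformly in $K$, and $e^{it\Lambda}$ is a strongly continuous group on $X$.
\item If $\sigma_0>\sigma$ and $N\ge14\sigma_0/(\sigma_0-\sigma)$, then $\norm f_X\lesssim\norm f_{H^N}+\norm{\ip x^{\sigma_0}f}_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The embedding follows from $\norm F_2\le\norm F_{Y_\lambda}$ and $w(\lambda)\ge\lambda_+^6$. The $X$ norm is a sum of seminorms that are continuous on $L^2$, so it is lower semicontinuous by Fatou's lemma. These two facts imply completeness.

(b) Let $g$ be a $(\mu,r)$-packet. By \eqref{eq:Y} and \eqref{eq:speed} with $s=2$ and $\rho=r+|t|$,
\[
\norm{e^{it\Lambda}P'_\mu g}_X\lesssim w(\mu)(r+|t|)^\sigma.
\]
Hence the expansion $f=\sum c_{\mu,r}\bar P_\mu g_{\mu,r}$ from \eqref{eq:atoms} converges in $X$. Its terms have Fourier transforms in $C_c^\infty(\R^3\setminus\{0\})$, which proves density. The same bound shows that $\norm{e^{it\Lambda}}_{X\to X}\lesssim\ip t^\sigma$. It also gives $\norm{P_{\le K}}_{X\to X}\lesssim1$, because $P_{\le K}\bar P_\mu$ is of the form $P'_\mu$. Continuity in $t$ is clear on the dense class, and so holds on $X$.

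(c) Normalize the right hand side to be $1$. For $\lambda\ge1$ let $s=(\sigma+\sigma_0)/2$. By \eqref{eq:Y} and H\"older's inequality,
\[
\norm{P_\lambda f}_{Y_\lambda}\lesssim\norm{\ip x^{\sigma_0}P_\lambda f}_2^{s/\sigma_0}\norm{P_\lambda f}_2^{1-s/\sigma_0}\lesssim\lambda^{-7}.
\]
For $\lambda<1$ we use $\ip{\lambda^2x}^{\sigma_0}\lesssim\ip{\lambda(x-y)}^{\sigma_0}(1+\lambda^{\sigma_0}|y|^{\sigma_0})$ and Young's inequality. This gives
\[
\norm{P_\lambda f}_{Y_\lambda}\lesssim\norm{\ip{\lambda^2x}^{\sigma_0}P_\lambda f}_2\lesssim\lambda^{3/4}\norm f_{4/3}+\lambda^{\sigma_0}\norm{|x|^{\sigma_0}f}_2\lesssim\lambda^{3/4}.
\]
Both bounds are summable against $w(\lambda)$.
\end{proof}

\end{document}
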